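# An absorbing phase for the diffusive epidemic process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the diffusive epidemic process has an absorbing phase, in every dimension and for all positive diffusion constants. In this model healthy particles (type $A$) and infected particles (type $B$) perform simple random walks on $\mathbb Z^d$ with jump rates $D_A$ and $D_B$. Infection passes between particles at the same site, and $B$-particles recuperate at rate $\lambda$. The initial particle numbers are i.i.d. Poisson variables of mean $\mu$. We prove that for each $\lambda>0$ there is a $\mu_0>0$, independent of the infection rate, such that for $\mu\le\mu_0$ every finite infection dies out, and an infection which starts with all particles eventually leaves every site for good. For a finite infection rate the same holds at any density if $\lambda$ is large. When $D_A\ne D_B$ the particle positions depend on the infection, and neither monotonicity nor a Poisson description of the particles is available.

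## 1. Introduction

In [KSc] Kesten and Sidoravicius established a phase transition for an infection with recuperation among random walkers. They assumed that healthy and infected particles move in the same way. The infection then merely colors a stationary Poisson system of independent walks.

The diffusive epidemic process of [KSS] and [WOH] has two jump rates, $D_A$ and $D_B$. It is a standard model in the physics of absorbing states with a conserved density, and its critical behavior is expected to depend on the sign of $D_A-D_B$ (see [WOH], [PWF], [DRS]). These studies presuppose that the infection disappears at low density. To our knowledge, extinction has not been proved for any pair of distinct positive jump rates. The difficulty is that the infection now moves mass. Particles collect where they are slow, and one has to rule out that the infection builds for itself the dense regions in which it can live. We do so in this paper.

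We first describe the model. A particle of type $\eta\in\{A,B\}$ jumps at rate $D_\eta>0$ to a uniformly chosen neighbor. Put
$$N_\eta(x,t)=\text{number of $\eta$-particles at $x$ at time $t$},\qquad N=N_A+N_B .$$
The $N(x,0)$, $x\in\mathbb Z^d$, are i.i.d. Poisson variables of mean $\mu$. Call a site *crowded* if it holds at least two particles, of which at least one has type $B$. A *rule* for the changes of type is any prescription of the following form.

- A $B$-particle which is alone at its site turns into an $A$-particle at rate $\lambda>0$.
- At a crowded site the number of $B$-particles may change, with $N$ fixed, at finite rates which depend only on $(N_A,N_B)$ at that site.
- If the target of a jump is crowded after the jump, then the number of $B$-particles there may be reset at once, with $N$ fixed. The probabilities depend only on $(N_A,N_B)$ at that site and on the type of the arriving particle.

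No other changes of type occur. The main examples are these.

(a) *The diffusive epidemic process.* Each $A$-particle at $x$ becomes infected at rate $\beta N_B(x,t)$, and each $B$-particle recuperates at rate $\lambda$.

(b) *Instantaneous infection.* All particles at a site with a $B$-particle have type $B$, so that only solitary particles can recuperate.

(c) *The rule of* [KSc]. An $A$-particle is infected when it jumps onto a $B$-particle or a $B$-particle jumps onto it. Each $B$-particle recuperates at rate $\lambda$.

For a finite set $\Lambda\subset\mathbb Z^d$, the infection *starts in* $\Lambda$ if all $B$-particles lie in $\Lambda$ at time 0. The types inside $\Lambda$ may depend on the initial positions in any way. The infection *dies out* if almost surely there are no $B$-particles from some time on. Our main result is the following.

**Theorem 1.** *Let $d\ge1$ and $D_A,D_B,\lambda>0$. There exist $\mu_0>0$ and $C_1<\infty$, depending only on these parameters, with the following property. For every rule, every $\mu\le\mu_0$ and every finite $\Lambda$, an infection which starts in $\Lambda$ dies out, and*
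$$E\int_0^\infty\sum_xN_B(x,t)\,dt\le C_1|\Lambda|.\tag{1.1}$$

**Theorem 2.** *Let $d\ge1$ and $D_A,D_B,\mu>0$, and take rule (a) with any finite $\beta$, or rule (c). There exist $\lambda_0,C_1<\infty$ such that the conclusions of Theorem 1 hold for all $\lambda\ge\lambda_0$ and all finite $\Lambda$.*

Since (1.1) is linear in $|\Lambda|$, we can also treat the process in which every particle is initially infected. It is constructed in Section 7.

**Theorem 3.** *Under the hypotheses of Theorem 1 or Theorem 2, let all particles have type $B$ at time 0. Then $E\int_0^\infty N_B(\mathbf 0,t)\,dt\le C_1$, and almost surely each site is free of $B$-particles from some time on.*

**Remark 1.** Dauvergne and Sly [DS] proved that for unequal jump rates the infection spreads at linear speed, and that it can survive if recuperation is slow. Our theorems concern the opposite phase. We do not prove survival for large $\mu$ at a fixed $\lambda$. Nor do we show that a single critical value separates the two phases; no monotonicity in $\mu$ or $\lambda$ is known when $D_A\neq D_B$.

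**Remark 2.** Rule (b) with $D_A=0$ gives activated random walks. Their absorbing phase was established by Rolla and Sidoravicius [RS] for $d=1$, and by Sidoravicius and Teixeira [ST] for all $d$. Those proofs use the Abelian property, which is lost when the healthy particles move. Theorem 1 is false for $D_B=0$, because under rule (b) two $B$-particles at one site then stay infected forever.

**Remark 3.** Theorem 2 does not extend to rule (b). For equal jump rates Baldasso and Stauffer [BS] showed that at high density this infection survives for every $\lambda$. Recent work on infections carried by other motions includes [BHO] for the zero range process and [G] for Brownian particles.

**Remark 4.** In [KSc] one $B$-particle is added at the origin. This changes the law of the initial positions in an absolutely continuous way, so our extinction statements cover that initial state too. For rule (c) with $D_A=D_B$ the extinction in Theorem 2 is the result of [KSc].

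The method rests on the central idea of [KSc], which goes back to [KSa] and [KSb]. In a Poisson system of independent walks one can control the particle density on *all* connected space-time sets simultaneously. One descends through a sequence of scales, and at each scale one conditions on a good configuration at an earlier time. The resulting bound applies to the set visited by an infection, however that set depends on the walks. Section 3 proves the version which we need.

Our particles are not such a system, so two further steps are required. In Section 2 we couple them to a Poisson system of *free* particles. An energy inequality shows that the excess collisions among the real particles are paid for by encounters between $B$-particles and free particles. This is a particle analogue of the $H^{-1}$, or duality, estimate for reaction-diffusion systems (see [PS]). In Section 4 we show that a free particle cannot meet $B$-particles often unless the real particles near it collide much more often among themselves. Sections 5, 6 and 7 then prove the three theorems.

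We use $K$ and $K_i$ for finite positive constants which may change from line to line. Unless stated otherwise they depend only on $d,D_A,D_B$. The constants $C_i$ keep their values. We write $\|x\|$ for the $\ell^\infty$ norm, $\mathcal C(m)=[-m,m]^d$, $|S|$ for the cardinality of $S$, and $I[\,\cdot\,]$ for an indicator. Further
$$D_-=\min(D_A,D_B),\qquad D_+=\max(D_A,D_B).$$
We choose the unit of time so that $D_A=1$. Finally $p_t(x)$ is the probability that a rate 1 simple random walk from $\mathbf 0$ is at $x$ at time $t$, and $\Delta$ is the generator of this walk. We shall use that $p_t(x)\le p_t(\mathbf 0)\le Kt^{-1/2}$.

## 2. A comparison with free particles

We begin with a construction. Give each particle a uniform random label, an i.i.d. sequence of steps, and a Poisson clock of rate $D_+$. When its clock rings, a particle of type $\eta$ takes its next step with probability $D_\eta/D_+$. Independent marks on the rings decide this, as well as any reset on arrival. Independent Poisson processes attached to the sites produce the other changes of type. The labels decide which individuals change type.

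Let $\Lambda\subset\mathcal C(n)$. Let $\tau_n$ be the minimum of $n$ and the first time a $B$-particle jumps out of $\mathcal C(n)$. The *$n$-process* follows the rule until $\tau_n$, and at that time all particles turn into $A$-particles. It is well defined, because only finitely many particles can reach $\mathcal C(n)$ by time $n$. All estimates in Sections 2–6 are for the $n$-process and are uniform in $n$. The truncation is removed at the end of Section 5.

For these estimates we use another realization of the $n$-process, a version of the basic coupling of [L]. We call its particles *real*. At the starting point of each real particle place one *free* particle. The free particles perform independent rate $D_A$ walks, and $N^*(x,t)$ is their number at $(x,t)$.

At each site we keep $\min(N_A,N^*)$ of the $A$-particles *matched* with distinct free particles at that site. A matched $A$-particle jumps together with its partner. Unmatched real particles jump independently, at the rates of their types. A match is dissolved only when its real particle is infected. A new match is formed whenever an unmatched $A$-particle and an unmatched free particle are at the same site. Types change according to the rule.

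Every real particle then jumps at its prescribed rate, and no two real particles jump together. So the real particles perform the $n$-process. Stopping times will refer to the filtration $\{\mathcal F_t\}$ of the joint system.

Let $U(x,t)$ be the number of unmatched real particles at $(x,t)$. Then
$$N_B\le U\le N\le U+N^*.\tag{2.1}$$
The three quantities which we shall compare are
$$\mathcal I=E\int_0^\infty\sum_xN_B\,dt,\qquad \mathcal J=E\int_0^\infty\sum_xU(U-1)\,dt,\qquad \mathcal M=E\int_0^\infty\sum_xN_BN^*\,dt.$$
Let $V$ be the number of free particles which visit $\mathcal C(n)$ by time $n$. It is a Poisson variable with finite mean. Only these free particles can ever be unmatched, and there are as many unmatched real particles as unmatched free ones. Hence $\mathcal I\le nEV<\infty$ and $\mathcal M\le nEV^2<\infty$.

**Lemma 4.** *We have $\mathcal J\le(2D_+/D_-)\,\mathcal M$.*

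*Proof.* Let $a(x)=\int_0^\infty[p_t(\mathbf 0)-p_t(x)]\,dt$ be the potential kernel. It is finite in every dimension, $a(\mathbf 0)=0$, and $\Delta a(x)=I[x=\mathbf 0]$.

The function $w=N-N^*$ has finite support and sum zero. Define
$$\mathcal E(t)=-\sum_{x,y}w(x,t)w(y,t)\,a(x-y)=\int_0^\infty\sum_{x,y}w(x,t)w(y,t)\,p_s(x-y)\,ds.$$
Since $p_s$ is positive definite, $\mathcal E(t)\ge0$. Also $\mathcal E(0)=0$.

Number the unmatched particles, real and free. Let $y_i$ be the position of the $i$-th one and $D_i$ its jump rate. Let $q_i=1$ if it is real and $q_i=-1$ if it is free. Then
$$\mathcal E=-\sum_{i\ne j}q_iq_j\,a(y_i-y_j).$$
The function $w$ is not affected by jumps of matched pairs, by changes of type, or by changes in the matching. Therefore the drift of $\mathcal E$ equals
$$-2\sum_{i\ne j}D_iq_iq_jI[y_i=y_j].\tag{2.2}$$

Consider a site with $b$ particles of type $B$, $u$ unmatched $A$-particles and $v$ unmatched free particles. By construction $uv=0$. So this site contributes to the sum in (2.2) the amount
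$$D_Bb(b-1)+(D_A+D_B)bu+D_Au(u-1)+D_Av(v-1)-(D_A+D_B)bv.$$
As $U=b+u$ and $v\le N^*$, this is at least $D_-U(U-1)-2D_+N_BN^*$.

Let $\sigma_k$ be the minimum of $k$ and the first time when there are more than $k$ unmatched particles, or one of them is outside $\mathcal C(k)$. Then $\sigma_k\uparrow\infty$. Up to $\sigma_k$ both $\mathcal E$ and its jump rate are bounded. Dynkin's formula and $\mathcal E(\sigma_k)\ge0$ give
$$D_-E\int_0^{\sigma_k}\sum_xU(U-1)\,dt\le2D_+\mathcal M.$$
Now let $k\to\infty$. ∎

Next we introduce blocks. Let $T\ge1$ be an integer. For $z=(\mathbf i,k)\in\mathbb Z^d\times\mathbb Z$ put
$$Q(\mathbf i)=\prod_{s=1}^d[i(s)T,(i(s)+1)T),\qquad \mathcal B(z)=Q(\mathbf i)\times[kT,(k+1)T).$$
Two points of $\mathbb Z^{d+1}$ are neighbors if their $\ell^\infty$ distance is 1. An *animal* is a finite connected subset of $\mathbb Z^{d+1}$.

Call $z$ *active* if $N_B\ge1$ somewhere in $\mathcal B(z)$, and let $\mathcal A$ be the set of active points. Call $(\mathbf i,0)$ a *root* if $Q(\mathbf i)$ meets $\Lambda$. There are at most $|\Lambda|$ roots.

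**Lemma 5.** *Every component of $\mathcal A$ contains a root, and $E|\mathcal A|\le K(|\Lambda|+\mathcal I/T)$.*

*Proof.* A site without $B$-particles can acquire one only through the jump of a $B$-particle. So if $N_B(x,t)\ge1$, there is a path $\gamma:[0,t]\to\mathbb Z^d$ from $\Lambda$ to $x$ such that $N_B(\gamma(s),s)\ge1$ for all $s$, and each jump of $\gamma$ is a jump of a $B$-particle. This proves the first claim.

Let $\Theta(z)$ be the total time spent by $B$-particles in $\mathcal B(z)$, plus the number of their jumps which end in $\mathcal B(z)$. Then $E\sum_z\Theta(z)=(1+D_B)\mathcal I$.

For an active $z$ take $(x,t)\in\mathcal B(z)$ and $\gamma$ as above. Follow $\gamma$ backwards until $T$ units of time have passed, or $T$ jumps have been seen, or time 0 is reached. This piece lies in the blocks $\mathcal B(z')$ with $\|z'-z\|\le1$. In the first two cases the sum of $\Theta(z')$ over these $z'$ is at least $T$. In the third case $z$ is within distance 1 of a root. Thus
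$$|\mathcal A|\le3^{d+1}\Big(|\Lambda|+T^{-1}\sum_z\Theta(z)\Big).\qquad∎$$

## 3. The number of free particles on an animal

This section concerns the free particles only. They form a stationary Poisson system, which we extend to negative times. Let $\mathcal F^*_t$ be the $\sigma$-field generated by their paths up to time $t$, and put
$$Y(z)=\text{number of free particles which visit }\mathcal B(z).$$
An animal can follow a single particle forever, so the average of $Y$ on the worst animal is not small, even at low density. What we need is a bound on this average which does not depend on $T$.

**Proposition 6.** *There is a constant $C_2$, depending on $d$ only, and for each $T$ there is a $\mu(T)>0$, such that the following holds for $\mu\le\mu(T)$. For each $z_0$ there is a random variable $\Xi(z_0)\ge0$ with $E\,\Xi(z_0)\le1$ such that almost surely*
$$\sum_{z\in\mathcal S}Y(z)^3\le C_2|\mathcal S|+\Xi(z_0)\quad\text{for all animals }\mathcal S\ni z_0.\tag{3.1}$$

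We first prove a counting lemma of the kind used for greedy lattice animals in [CGGK]. Put $\alpha=(d+1)(d+6)+5$. An *$R$-class* is a coset of $R\,\mathbb Z^{d+1}$.

**Lemma 7.** *There is an $R_0=R_0(d)$ such that the following holds for integers $R\ge R_0$. Let $F(z)$, $z\in\mathbb Z^{d+1}$, be events with*
$$P\Big\{\bigcap_{z\in S}F(z)\Big\}\le R^{-\alpha|S|}\tag{3.2}$$
*for every finite subset $S$ of an $R$-class. Then there is a $\Xi\ge0$ with $E\,\Xi\le R^{-4}$ such that*
$$\sum_{z\in\mathcal S}I[F(z)]\le R^{-4}|\mathcal S|+\Xi\quad\text{for all animals }\mathcal S\ni\mathbf 0.$$

*Proof.* Fix a class and put $\nu=R^{d+5}$. Suppose that an animal $\mathcal S\ni\mathbf 0$ contains $h>|\mathcal S|/\nu$ points of this class at which $F$ occurs. Walk around a spanning tree of $\mathcal S$, starting at $z_0=\mathbf 0$, and list these points as $z_1,\dots,z_h$ in the order of their first visits. Then
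$$\sum_{l=1}^h\|z_l-z_{l-1}\|\le2|\mathcal S|\le2\nu h.$$
By (3.2), the probability that $h$ distinct points with these properties exist is at most
$$R^{-\alpha h}e^{2h}\Big(\sum_ze^{-\|z\|/\nu}\Big)^h\le\big(K_1R^{-\alpha}\nu^{d+1}\big)^h=:\varepsilon^h,$$
where $K_1=K_1(d)$. For large $R$ we have $\varepsilon\le1/2$.

The number of occurrences of $F$ in this class on any $\mathcal S\ni\mathbf 0$ is thus at most $|\mathcal S|/\nu$ plus a random variable, not depending on $\mathcal S$, of mean at most $\sum_hh\varepsilon^h\le4\varepsilon$. Sum over the $R^{d+1}$ classes. We have $R^{d+1}/\nu=R^{-4}$, and $4\varepsilon R^{d+1}=4K_1R^{-5}\le R^{-4}$ for $R\ge4K_1$. ∎

*Proof of Proposition 6.* By translation invariance we may take $z_0=\mathbf 0$.

Step (i). We define the scales and the bad events. For $z=(\mathbf i,k)$ let $x_z=T\mathbf i$ and $t_z=(k+2)T$, and put
$$u_j(z)=\sum_yN^*(y,t_z-2^j)\,p_{2^j}(x_z-y).$$
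This is the conditional mean of $N^*(x_z,t_z)$ given $\mathcal F^*_{t_z-2^j}$. It takes the place of the particle count on a pedestal in [KSc].

Let $j_0$ be a large integer, depending on $d$ and $T$, with $2^{j_0}\ge\max\{2T,R_0,16(\alpha+1),64\}$. Further requirements on $j_0$ appear below. For $j\ge j_0$ set
$$\gamma=2^{-j_0/8},\qquad \mu(T)=\gamma/2,\qquad\gamma_j=\gamma(1+1/j),\qquad h_j=16(\alpha+1)2^{j-j_0}.$$
Note that $h_j\le2^j$. Define
$$F_j(z)=\{u_j(z)>\gamma_j,\ u_{j+1}(z)\le\gamma_{j+1}\},\qquad F'_j(z)=\{u_j(z)\le\gamma_j,\ Y(z)>h_j\}.$$

The variable $u_l(z)$ has mean $\mu\le\gamma/2$ and variance $\mu p_{2^{l+1}}(\mathbf 0)$, which tends to 0. So almost surely $u_l(z)\le\gamma_l$ for infinitely many $l$. Consequently
$$I[Y(z)>h_j]\le I[F'_j(z)]+\sum_{l\ge j}I[F_l(z)].$$
Since $Y^3\le h_{j_0}^3+\sum_{j\ge j_0}h_{j+1}^3I[Y>h_j]$, we obtain
$$Y(z)^3\le h_{j_0}^3+\sum_{j\ge j_0}2^{3j+4}\big(I[F_j(z)]+I[F'_j(z)]\big).\tag{3.3}$$

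Step (ii). We verify (3.2) for $F_j$ with $R=2^{j+1}$. Write $s=2^j$. First let $S$ be a finite subset of an $R$-class all of whose points have the same $t_z=t$. Put
$$f(y)=\sum_{z\in S}p_s(x_z-y).$$
The $x_z$ are at least $2s$ apart, so at most one of them is at distance less than $s$ from $y$. By Chebyshev's inequality, $f\le p_s(\mathbf 0)+1/s\le K_2s^{-1/2}$.

Let $\delta=1/(2j(j+2))$, so that $\gamma_j=(1+2\delta)\gamma_{j+1}$, and let $\theta=\delta s^{1/2}/K_2$. Then $e^{\theta f}-1\le(1+\delta)\theta f$. Now $\sum_{z\in S}u_j(z)$ is the sum of $f$ over the positions of the free particles at time $t-s$. Given $\mathcal F^*_{t-2s}$ these positions are independent. Hence
$$E\Big\{\exp\Big[\theta\sum_{z\in S}u_j(z)\Big]\,\Big|\,\mathcal F^*_{t-2s}\Big\}\le\exp\Big[(1+\delta)\theta\sum_{z\in S}u_{j+1}(z)\Big].$$
The $u_{j+1}(z)$ are $\mathcal F^*_{t-2s}$-measurable, so Markov's inequality yields
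$$P\Big\{\bigcap_{z\in S}F_j(z)\,\Big|\,\mathcal F^*_{t-2s}\Big\}\le\exp[-\theta\delta\gamma|S|]\le\exp\big[-K_3j^{-4}2^{3j/8}|S|\big].\tag{3.4}$$
For large $j_0$ this is at most $R^{-\alpha|S|}$ for all $j\ge j_0$.

A general finite subset of an $R$-class splits into such layers, whose times differ by at least $R$. The events of the earlier layers belong to the $\sigma$-field in (3.4). So (3.2) follows by successive conditioning.

Step (iii). We verify (3.2) for $F'_j$ with $R=s=2^j$. As in Step (ii), it suffices to take $S$ in one layer, with $t_z=t$, and to condition on $\mathcal F^*_{t-s}$.

Let $c_T=\min\{p_r(y):\|y\|\le T,\ T\le r\le2T\}>0$. Consider a free particle which is at $y$ at time $t-s$, and let $W$ be the number of blocks $\mathcal B(z)$, $z\in S$, which it visits. After a visit to $\mathcal B(z)$ it has probability at least $c_T$ to be at $x_z$ at time $t$. Thus
$$P\{W\ge1\}\le c_T^{-1}\sum_{z\in S}p_s(x_z-y).$$

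Take $\theta=(j_0\log2)/16$. The blocks are at least $(s-1)T$ apart. So $W-1$ is at most $1/((s-1)T)$ times the number of jumps in the $T$ time units after the first visit. This number is Poisson with mean $T$. Since $\theta\le(s-1)/4$, we find
$$E\{e^{\theta(W-1)}\mid W\ge1\}\le\exp[2\theta/(s-1)]\le2.$$
Therefore $Ee^{\theta W}\le1+2e^\theta P\{W\ge1\}$. Multiplying over the particles gives
$$E\Big\{\exp\Big[\theta\sum_{z\in S}Y(z)\Big]\,\Big|\,\mathcal F^*_{t-s}\Big\}\le\exp\Big[2e^\theta c_T^{-1}\sum_{z\in S}u_j(z)\Big].$$

We have $\gamma_j\le2\gamma$, and $4\gamma e^\theta/c_T=4\cdot2^{-j_0/16}/c_T\le1$ for large $j_0$. Hence the conditional probability of $\bigcap_{z\in S}F'_j(z)$ is at most $q^{|S|}$, where
$$q=e^{1-\theta h_j}=e\cdot2^{-(\alpha+1)j_02^{j-j_0}}\le e\cdot2^{-(\alpha+1)j}\le R^{-\alpha}.$$

Step (iv). Apply Lemma 7 to each of the families $F_j$ and $F'_j$, and substitute in (3.3). Because $\sum_{j\ge j_0}2\cdot2^{3j+4}2^{-4j}\le1$, we obtain (3.1) with $C_2=(16(\alpha+1))^3+1$. ∎

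For an integer $\kappa\ge1$ let $\mathcal A_\kappa$ be the set of $(\mathbf i,k)$ with $k\ge0$ which lie within distance $\kappa$ of $\mathcal A$.

**Corollary 8.** *If $\mu\le\mu(T)$, then*
$$E\sum_{z\in\mathcal A_\kappa}Y(z)^3\le K(2\kappa+1)^{d+1}\big(|\Lambda|+\mathcal I/T\big).\tag{3.5}$$
*For $T=1$ this holds for every $\mu$, with a constant $K$ which also depends on $\mu$.*

*Proof.* Each component of $\mathcal A_\kappa$ is an animal which contains a root. By (3.1), the sum in (3.5) is at most $C_2|\mathcal A_\kappa|$ plus the sum of $\Xi(z_0)$ over all roots $z_0$. Now use Lemma 5.

For general $\mu$, split the free particles at random into $m=\lceil\mu/\mu(1)\rceil$ Poisson systems of density $\mu/m$, with counts $Y_1,\dots,Y_m$. Then $Y^3\le m^2\sum_lY_l^3$. Since (3.1) holds for all animals at once, it can be applied to each of these systems. ∎

## 4. Encounters of a free particle with $B$-particles

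We want to show that $\mathcal M$ is a small fraction of $\mathcal I+\mathcal J$. Corollary 8 alone does not give this, since it allows the infection to stay with one free particle all the time. In this section we show that a few real particles cannot keep up with a free particle, while many real particles must collide with each other.

From now on $\kappa=\lceil D_+/D_-\rceil+1$, and
$$G(x)=\int_0^{2D_+T}p_t(x)\,dt.$$
Then $G(\mathbf 0)\le KT^{1/2}$. The coordinates of the walk are independent, and their laws are symmetric and unimodal. Therefore
$$G(x)\ge G(y)\quad\text{if }|x(s)|\le|y(s)|\text{ for }1\le s\le d.\tag{4.1}$$
For a stopping time $\sigma$ we write $E_\sigma$ for conditional expectation given $\mathcal F_\sigma$, on the event $\{\sigma<\infty\}$. We use the same letter for a particle and its path.

**Lemma 9.** *Let $X,X'$ be distinct real particles and $Z$ a free particle. Then*
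$$E_\sigma\int_\sigma^{\sigma+T}I[X(t)=Z(t),\ X\text{ has type }B]\,dt\le\frac{G(X(\sigma)-Z(\sigma))}{2D_-},\tag{4.2}$$
$$E_\sigma\int_\sigma^{\sigma+\kappa T}I[X(t)=X'(t)]\,dt\ge\frac{G(X(\sigma)-X'(\sigma))}{2D_+}.\tag{4.3}$$

*Proof.* Let $W(t)$ be either $X(t)-Z(t)$ or $X(t)-X'(t)$. It takes simple random walk steps at an adapted rate $c(t)$. This rate is 0 while the two particles are matched with each other, and it lies in $[2D_-,2D_+]$ otherwise. Put
$$\Gamma(t)=\int_\sigma^tc(r)\,dr,\qquad\psi(s,x)=\int_0^{(2D_+T-s)^+}p_r(x)\,dr.$$
For $s<2D_+T$ we have $\partial_s\psi+\Delta\psi=-I[x=\mathbf 0]$. Hence
$$\psi(\Gamma(t),W(t))+\int_\sigma^tc(r)\,I[W(r)=\mathbf 0,\ \Gamma(r)<2D_+T]\,dr,\qquad t\ge\sigma,$$
is a bounded martingale with initial value $G(W(\sigma))$.

For (4.2), stop at $\sigma+T$. Use that $\psi\ge0$, that $\Gamma(r)<2D_+T$ for $r<\sigma+T$, and that a $B$-particle is unmatched. For (4.3), stop at $\sigma+\kappa T$. At that time $\Gamma\ge2D_+T$, so that $\psi=0$. ∎

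Let $Q=Q(\mathbf i)$, and let $Q'$ and $Q''$ be the concentric cubes of sides $3T$ and $5T$.

**Lemma 10.** *There is a $T_0=T_0(d,D_A,D_B)$ such that the following holds for $T\ge T_0$. Let $\sigma$ be a stopping time, $0<\delta\le1$, and $Z$ a free particle, chosen in an $\mathcal F_\sigma$-measurable way, with $Z(\sigma)\in Q$. Then*
$$E_\sigma\int_\sigma^{\sigma+T}I[Z(t)\in Q]\,N_B(Z(t),t)\,dt\le K\big(\delta H+T^{2/3}/\delta\big),\tag{4.4}$$
*where*
$$H=E_\sigma\int_\sigma^{\sigma+\kappa T}\sum_{x\in Q''}N(x,t)(N(x,t)-1)\,dt.$$

*Proof.* We use two elementary facts. First, for integers $m\ge0$,
$$m\le\delta m(m-1)+2/\delta.\tag{4.5}$$
Second, a real particle takes symmetric steps at a rate at most $D_+$. The exponential martingale bound therefore shows that, from any stopping time on,
$$P\{\text{the particle moves a distance at least $T$ within time }\kappa T\}\le2d\,e^{-K_4T}.\tag{4.6}$$
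Let $\mathcal N$ be the set of real particles in $Q'$ at time $\sigma$.

Step (i). By (4.2), the particles in $\mathcal N$ contribute at most
$$(2D_-)^{-1}\sum_{X\in\mathcal N}G(X(\sigma)-Z(\sigma))$$
to the left side of (4.4).

Partition $\mathbb Z^d$ into boxes which are products of sets of the form $\{0\}$, $[2^l,2^{l+1})$ or $-[2^l,2^{l+1})$, $l\ge0$. If $x,x',y$ lie in the same box, then $|x(s)-x'(s)|\le|y(s)|$ for all $s$. By (4.1), $G(x-x')$ is then at least the maximum of $G$ on that box.

The points $X(\sigma)-Z(\sigma)$, $X\in\mathcal N$, lie in $\mathcal C(2T)$, and this cube meets at most $K(\log 2T)^d$ boxes. Apply (4.5) to the number of these points in each box, and multiply by the maximum of $G$ on the box. Since $G(\mathbf 0)(\log2T)^d\le KT^{2/3}$, we get
$$\sum_{X\in\mathcal N}G(X(\sigma)-Z(\sigma))\le\delta\sum_{\substack{X,X'\in\mathcal N\\X\ne X'}}G(X(\sigma)-X'(\sigma))+KT^{2/3}/\delta.\tag{4.7}$$

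Step (ii). We bound the double sum in (4.7). A collision of $X$ and $X'$ is counted in $H$ unless $X$ has left $Q''$. By (4.3) and (4.6), the double sum is at most
$$2D_+H+KTe^{-K_4T}|\mathcal N|^2.$$
Two particles at one site both stay there for a unit of time with probability at least $e^{-2D_+}$. So $\sum_{x\in Q'}N(N-1)$ at time $\sigma$ is at most $e^{2D_+}H$. By Schwarz' inequality and $N^2\le2N(N-1)+1$,
$$|\mathcal N|^2\le(3T)^d\big(2e^{2D_+}H+(3T)^d\big).$$
For large $T$ the double sum is therefore at most $KH+1$. Thus the contribution of $\mathcal N$ obeys the bound in (4.4).

Step (iii). A real particle outside $\mathcal N$ contributes at most $T$. It contributes nothing unless it enters $Q'$ during $(\sigma,\sigma+T]$ and then moves a distance at least $T$ within time $T$. By (4.5), the conditional expectation of the number of entries is at most
$$D_+E_\sigma\int_\sigma^{\sigma+T}\sum_{x\in Q''}N(x,t)\,dt\le D_+\big(\delta H+2T(5T)^d/\delta\big).$$
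By (4.6) these particles contribute at most $2dTe^{-K_4T}$ times this quantity. For large $T$ this is at most $\delta H+1/\delta$. ∎

## 5. Extinction for small $\mu$

We now combine the preceding estimates.

**Lemma 11.** *If $T\ge T_0$ and $\mu\le\mu(T)$, then*
$$\mathcal M\le KT^{-1/6}(\mathcal I+\mathcal J)+KT^{5/6}|\Lambda|.\tag{5.1}$$

*Proof.* Fix a block $\mathcal B(z)$ with $z=(\mathbf i,k)$, $k\ge0$. List the free particles which meet a $B$-particle in this block in the order of their first such meetings, breaking ties by labels. Let $Z_r$ be the $r$-th one and $\sigma_r$ the time of its first meeting. Put $\sigma_r=\infty$ if there is no $r$-th one.

The $\sigma_r$ are stopping times. Moreover $\sigma_r<\infty$ implies $z\in\mathcal A$ and $r\le Y(z)$. The contribution of $Z_r$ to the integral of $N_BN^*$ over $\mathcal B(z)$ is at most the integral in (4.4), with $\sigma=\sigma_r$.

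Apply Lemma 10 with $\delta=T^{-1/6}r^{-2}$, and sum over $r$ and $z$. We have $\sum_rr^{-2}\le2$ and $\sum_{r\le Y}r^2\le Y^3$. Also $Q''\times[\sigma_r,\sigma_r+\kappa T]$ is covered by the blocks with nonnegative time index within distance $\kappa$ of $z$. This gives
$$\mathcal M\le KT^{-1/6}E\sum_{z\in\mathcal A_\kappa}\int_{\mathcal B(z)}N(N-1)+KT^{5/6}E\sum_{z\in\mathcal A}Y(z)^3,\tag{5.2}$$
where the integral over a block includes the sum over its sites.

We claim that
$$N(N-1)\le4U(U-1)+4(N^*)^2.$$
If $N^*=0$, then $N=U$ and this is clear. If $N^*\ge1$, it follows from $N^2\le2U^2+2(N^*)^2$ and $U^2\le2U(U-1)+1$.

The integral of $(N^*)^2$ over $\mathcal B(z)$ is at most $TY(z)^2\le TY(z)^3$. So (5.2) yields
$$\mathcal M\le KT^{-1/6}\mathcal J+KT^{5/6}E\sum_{z\in\mathcal A_\kappa}Y(z)^3.$$
Corollary 8 now gives (5.1). ∎

Recuperation enters the proof of Theorem 1 only through the next lemma.

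**Lemma 12.** *For every rule,*
$$\mathcal I\le|\Lambda|/\lambda+(1+4D_+/\lambda)(\mathcal J+\mathcal M).$$

*Proof.* Let $L(t)$ be the number of $B$-particles which are alone at their sites. Then $L(0)\le|\Lambda|$, and recuperations decrease $L$ at rate $\lambda L$. It can increase only when a particle jumps away from a crowded site, and then by at most 2. Hence
$$\lambda E\int_0^\infty L(t)\,dt\le|\Lambda|+2D_+E\int_0^\infty\sum_{x\text{ crowded}}N(x,t)\,dt.$$
At a crowded site we have $N\le2N_B(N-1)$ and $N_B\le N_B(N-1)$. By (2.1) we also have there
$$N_B(N-1)\le U(U-1)+N_BN^*.$$
Every $B$-particle is either alone or at a crowded site, so the lemma follows. ∎

*Proof of Theorem 1.* By Lemmas 4 and 12,
$$\mathcal I+\mathcal J\le C_3(|\Lambda|+\mathcal M),$$
where $C_3$ depends only on $d,D_A,D_B,\lambda$. Choose $T\ge T_0$ so large that $KC_3T^{-1/6}\le1/2$, with $K$ as in (5.1). Put $\mu_0=\mu(T)$.

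Since $\mathcal M<\infty$, we can solve (5.1) for $\mathcal M$. We find that for $\mu\le\mu_0$
$$\mathcal I\le C_1|\Lambda|,\tag{5.3}$$
with $C_1$ independent of $n$, $\Lambda$, $\mu$ and the rule. By Lemma 5, $E|\mathcal A|$ is also bounded uniformly in $n$.

It remains to remove the truncation. Build all $n$-processes from the same clocks, as at the start of Section 2. They then agree until they are truncated. Let $\Lambda\subset\mathcal C(n_0)$, and suppose that $B$-particles are still present just before $\tau_n$. Then either $\int_0^\infty\sum_xN_B\,dt\ge n$, or the infection has reached the boundary of $\mathcal C(n)$, in which case $|\mathcal A|\ge(n-n_0)/T$. By Markov's inequality the probability of this tends to 0 as $n\to\infty$.

So almost surely there is an $n$ for which the infection has disappeared before $\tau_n$. For such $n$ the truncation has no effect. The untruncated process is therefore defined for all times, and its infection dies out. Finally (1.1) follows from (5.3) and Fatou's lemma. ∎

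## 6. Extinction for large $\lambda$

*Proof of Theorem 2.* We take $T=1$, so that a block is a single site during a unit of time. In this section constants may also depend on $\mu$ and $\beta$, but not on $\lambda$. Put
$$\mathcal Y=E\sum_{z\in\mathcal A_1}Y(z)^3.$$
By Corollary 8, $\mathcal Y\le K(|\Lambda|+\mathcal I)$.

Since $N^*\le Y(z)$ on $\mathcal B(z)$, and $N_B^2\le N_B+U(U-1)$, we have
$$E\int_0^\infty\sum_yN^*(y,t)^2\,I\big[N_B(x,t)\ge1\text{ for some }x\text{ with }\|x-y\|\le1\big]\,dt\le\mathcal Y,\tag{6.1}$$
$$E\int_0^\infty\sum_xN_B^2\,dt\le\mathcal I+\mathcal J.\tag{6.2}$$
Lemma 4 and Schwarz' inequality give
$$\mathcal J\le K\mathcal M\le K(\mathcal I+\mathcal J)^{1/2}\mathcal Y^{1/2}.$$
All these quantities are finite, so $\mathcal J\le\mathcal I+K\mathcal Y$.

Under rule (a) or (c), new infections occur at a total rate at most
$$K\sum_{\|x-y\|\le1}N_B(x,t)N(y,t).$$
By (2.1), $N(y,t)\le1+(U(y,t)-1)^++N^*(y,t)$. Omitting $t$ from the notation, we obtain
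$$N_B(x)N(y)\le N_B(x)+N_B(x)^2+U(y)(U(y)-1)+N^*(y)^2I[N_B(x)\ge1].$$
By (6.1) and (6.2), the expected number of infections is therefore at most $K(\mathcal I+\mathcal J+\mathcal Y)$.

The expected number of recuperations is $\lambda\mathcal I$. It cannot exceed the expected number of initial $B$-particles plus the expected number of infections. Thus
$$\lambda\mathcal I\le\mu|\Lambda|+K(\mathcal I+\mathcal J+\mathcal Y)\le C_4(|\Lambda|+\mathcal I),$$
with $C_4$ independent of $\lambda$ and $n$. For $\lambda\ge\lambda_0:=2C_4$ this gives $\mathcal I\le|\Lambda|$. The truncation is removed as in Section 5. ∎

## 7. The process with all particles infected

Use the clocks of Section 2, and let $N^\Lambda_\eta$ refer to the process in which exactly the particles in $\Lambda$ are initially infected. For finite $\Lambda$ this process exists by Theorem 1 or Theorem 2. The next lemma bounds the speed at which a change of $\Lambda$ is felt. Its proof is a path count in the spirit of the upper bound for the spread in [KSb].

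**Lemma 13.** *For each $t$ there is a $c(t)<\infty$ such that the following holds for all $x$ and $m$. Outside an event of probability at most $e^{c(t)-m}$, all processes with a finite $\Lambda\supset x+\mathcal C(m)$ agree at $x$ during $[0,t]$.*

*Proof.* For a particle $\rho$ let $n(\rho)$ be the number of rings of its clock in $[0,t]$. Let $R(\rho)$ consist of its starting point and the sites reached by its first $n(\rho)$ steps. Whatever $\Lambda$ is, $\rho$ stays in $R(\rho)$ during $[0,t]$.

At time 0 declare all sites outside $x+\mathcal C(m)$ *tainted*. Whenever the clock of some $\rho$ rings while $R(\rho)$ contains a tainted site, declare all sites of $R(\rho)$ tainted.

Consider two of the processes. Only finitely many events in $[0,t]$ concern $x+\mathcal C(m)$. Induction over these events shows that an untainted site holds the same particles in both processes, with the same types and the same numbers of steps taken. Indeed, a ring of $\rho$ either affects only sites which are tainted afterwards, or it involves only untainted sites and has the same effect in both processes. The other changes of type depend on one site only.

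A particle can taint new sites only once. So if $x$ is tainted by time $t$, there are distinct particles $\rho_1,\dots,\rho_k$ with the following properties:

- their clocks have rings at times $s_1<\dots<s_k\le t$, respectively;
- $R(\rho_l)$ meets $R(\rho_{l+1})$ for $l<k$, and $x\in R(\rho_k)$;
- $\sum_ln(\rho_l)\ge m$.

We bound the expected number of such chains by the Mecke formula for the Poisson system. Given the $n(\rho_l)$ and the steps, there are at most $\prod_l(n(\rho_l)+1)^2$ choices for the starting points. The expected number of increasing choices of rings is $\prod_ln(\rho_l)/k!$. The indicator of the last property is at most $\exp[\sum_ln(\rho_l)-m]$.

The expected number of chains is therefore at most $e^{-m}\sum_kc(t)^k/k!$, where
$$c(t)=\mu E\{(\xi+1)^3e^\xi\}$$
and $\xi$ is Poisson with mean $D_+t$. ∎

*Proof of Theorem 3.* By Lemma 13, as $\Lambda\uparrow\mathbb Z^d$ the processes almost surely stabilize on every bounded space-time set. The limit does not depend on the exhausting sequence. It is thus translation invariant in law, and it follows the same local rules. This limit is the process with all particles initially infected, and $N_B$ now refers to it.

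Fix $t$, $m$ and $b$. For $x\in\mathcal C(n-m)$, Lemma 13 gives
$$E\int_0^t\min\{N_B(\mathbf 0,s),b\}\,ds\le E\int_0^tN_B^{\mathcal C(n)}(x,s)\,ds+tb\,e^{c(t)-m}.$$
Average over these $x$ and use (1.1). Then let $n\to\infty$, next $m\to\infty$, and finally $b,t\to\infty$. We obtain
$$E\int_0^\infty N_B(\mathbf 0,s)\,ds\le C_1.$$

By translation invariance, the expected number of jumps of $B$-particles to $\mathbf 0$ is at most $D_BC_1$. Each maximal time interval on which $N_B(\mathbf 0,\cdot)\ge1$ begins at time 0 or with such a jump. So almost surely there are finitely many of these intervals, and their total length is finite. Hence the origin, and likewise every other site, is free of $B$-particles from some time on. ∎
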